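\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\newcommand{\rin}{\mathrm{in}}
\newcommand{\rout}{\mathrm{out}}

\begin{document}

\begin{abstract}
We study the network model of a disordered superconductor of class D, in which each node carries a Haar distributed orthogonal matrix. Its mean conductance is the stiffness of a $\sigma$-model with non-compact supersymmetric target. We show that the intensities of a scattering state have the same law as the Green function of a random walk in a Dirichlet environment. We deduce that on every graph, the mean conductance is at least $4/\pi^2$ times the value given by Ohm's law. Our main result is that on the square lattice, for any number of channels, the mean conductance of an annulus of fixed shape tends to infinity with its size. The model is therefore a two-dimensional metal.
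\end{abstract}

\title{Metallic Conduction in Network Models of Class D}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Supersymmetric $\sigma$-models were introduced by Efetov \cite{Ef83} in order to decide whether a disordered sample is a metal or an insulator. They express the conductance as a Berezin integral over a product of non-compact symmetric superspaces. Alldridge, Hilgert and Palzer \cite{AHP12} showed that such an integral is fixed by the choice of a retraction, and computed the boundary terms by which two choices differ. Their stated motivation was harmonic analysis on these spaces, and its application to disordered metals and topological insulators. Harmonic analysis does determine the conductance of a wire \cite{Zir92}. For samples of higher dimension, the question of conduction has remained largely open.

Dimension two is the borderline case. For an ordinary conductor, scaling theory predicts that any amount of disorder produces an insulator \cite{AALR79}. For superconductors without time reversal and spin rotation symmetry, which form the symmetry class D, it predicts a \emph{thermal metal}, whose conductance grows without bound with the size of the sample \cite{SF00,BSZ00,RL00,CRK01}. In this paper, we prove that prediction for a network model.

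The model is as follows. Each directed edge of a graph carries $n$ real amplitudes. At each node, the incoming amplitudes are mapped to the outgoing ones by an independent, Haar distributed orthogonal matrix. Waves are fed in and absorbed at certain terminals, and the conductance $g$ is the total probability of transmission from one set of terminals to another.

Our starting point is an exact identity. Let each node ignore the direction of the incoming vector, and emit a vector of the same length in a fixed random direction. This turns the wave equation into a non-linear equation without interference. Nevertheless, for any given input, \emph{the law of the solution does not change}. It follows that the intensities of the wave are distributed as the expected edge crossings of a classical random walk, whose transition probabilities are independent Dirichlet vectors (Theorem~\ref{thm:corr}). From this we obtain, on every graph, the inequality
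\begin{equation}\label{eq:ohm-intro}
	\EE g\ge\frac4{\pi^2}\,g_{\mathrm{Ohm}},
\end{equation}
where $g_{\mathrm{Ohm}}$ is the conductance of the corresponding network of resistors (Theorem~\ref{thm:ohm}). The constant may be replaced by one which tends to $1$ as $n\to\infty$.

In the plane, $g_{\mathrm{Ohm}}$ is scale invariant, so \eqref{eq:ohm-intro} already excludes an insulator. Our main result (Theorem~\ref{thm:main}) shows that interference improves conduction by an unbounded factor. Let $g_L$ be the conductance between the inner and the outer boundary of the annulus $\{L\le|x|_\infty\le2L\}$ in $\ZZ^2$. Then for every $n\ge1$,
\begin{equation}\label{eq:main-intro}
	\lim_{L\to\infty}\EE g_L=\infty .
\end{equation}
For $d\ge3$ and large $n$, the same identity and a theorem of Bricmont and Kupiainen \cite{BK91} show that waves on $\ZZ^d$ propagate diffusively (Corollary~\ref{cor:diff}).

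To our knowledge, \eqref{eq:main-intro} is the first proof of unbounded conductance for a planar quantum lattice model at fixed disorder. Dynamical delocalisation is known for random Landau Hamiltonians \cite{GKS07}, where it has a topological origin. The $\mathbb H^{2|2}$ model, a simplified $\sigma$-model, has a diffusive phase in three dimensions \cite{DSZ10}, but its field decays in two \cite{KP21}. The recent theorems on planar $O(n)$ models \cite{OAI26,DHY26} establish a mass gap, which is the opposite of the behaviour found here.

Classical descriptions of network models are known in class C \cite{GLR99,BCC02}, and for directed waves, where no feedback occurs \cite{SKR92}. Sabot and Tarr\`es \cite{ST15} related the $\mathbb H^{2|2}$ model to reinforced walks. We have not found the present correspondence in the literature. On the probabilistic side, we owe two ideas to Sabot \cite{Sa11}: the time reversal property of Dirichlet environments, and the perturbation of their parameters along a flow. We also use Lawler's description of loop-erased walks \cite{LL10}. We do not need to know whether the planar Dirichlet walk is recurrent, since we prove \eqref{eq:main-intro} in either case.

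The results have the following limits. They concern zero quasi-energy, and they use that both signs of the determinant occur at each node, that is, that the disorder contains vortices. The predicted rate $\EE g_L\asymp\log L$ is not obtained.

\smallskip
The paper is arranged as follows. Section~\ref{sec:corr} defines the model and establishes the correspondence. Section~\ref{sec:ohm} contains the proof of \eqref{eq:ohm-intro}. In Section~\ref{sec:sigma}, we identify $\EE g$ with the stiffness of a $\sigma$-model, defined by a Berezin integral in the sense of \cite{AHP12}. Section~\ref{sec:plane} is devoted to the main result.

\section{Scattering states and Dirichlet environments}\label{sec:corr}

We begin with notation. A \emph{network} is a finite connected simple graph whose vertices are divided into a set $V$ of \emph{nodes} and a non-empty set $\partial$ of \emph{terminals}. Each edge is replaced by two opposite directed edges, and $E$ denotes the set of these. An edge $e\in E$ leads from $e^-$ to $e^+$, and its reverse is $\check e$. It is an \emph{input edge} if $e^-\in\partial$, and an \emph{output edge} if $e^+\in\partial$. It carries $n_e=n_{\check e}\ge1$ \emph{channels}.

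Let $\HH=\bigoplus_{e\in E}\RR^{n_e}$, with its Euclidean norm. For $\psi\in\HH$ and $v\in V$, we write
\[
	\psi_v^\rin=(\psi_e)_{e^+=v},\qquad\psi_v^\rout=(\psi_e)_{e^-=v}.
\]
Both vectors have $n_v=\sum_{e^-=v}n_e$ components.

\begin{definition}
Let $O_v\in O(n_v)$, $v\in V$, be independent and Haar distributed. We write $\EE$ for the expectation. Define a linear operator $U$ on $\HH$ by
\[
	(U\psi)^\rout_v=O_v\psi_v^\rin\quad(v\in V),\qquad(U\psi)_e=0\quad\text{on input edges}.
\]
\end{definition}

Clearly, $\|U\|\le1$.

\begin{lemma}\label{lem:inv}
Almost surely, $1-U$ is invertible.
\end{lemma}

\begin{proof}
Regard each channel as a directed edge, and identify all terminals. The resulting multigraph is connected and has equal in- and out-degrees, so it has an Euler circuit. The circuit determines a permutation matrix at each node, and for these matrices, $U$ is nilpotent. By changing signs of entries, we reach every connected component of $\prod_vO(n_v)$, and $U$ stays nilpotent. Thus, the analytic function $\det(1-U)$ does not vanish identically on any component.
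\end{proof}

\begin{definition}
An \emph{input} is a vector $\phi\in\HH$ supported on the input edges. Its \emph{scattering state} is $\psi=(1-U)^{-1}\phi$. Given a partition $\partial=A\sqcup B$ into non-empty sets, the \emph{conductance} is defined by Landauer's formula
\[
	g=\sum_c\sum_{e^+\in B}|\psi^c_e|^2 .
\]
Here, $c$ runs over the channels of the edges with $e^-\in A$, and $\psi^c$ is the scattering state of the unit vector $\delta_c$.
\end{definition}

We compare $U$ with a non-linear map. Let $u_v$, $v\in V$, be independent and uniformly distributed on the unit spheres of $\RR^{n_v}$. Define $F\colon\HH\to\HH$ by
\[
	F(\psi)_v^\rout=|\psi_v^\rin|\,u_v\quad(v\in V),\qquad F(\psi)_e=0\quad\text{on input edges}.
\]
This map is $1$-Lipschitz.

\begin{proposition}\label{prop:key}
Let $0<q<1$, and let $\phi\in\HH$ be arbitrary. Then the solutions of
\[
	\psi=qU\psi+\phi\qquad\text{and}\qquad\psi=qF(\psi)+\phi
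\]
have the same law.
\end{proposition}

\begin{proof}
The maps $1-qU$ and $1-qF$ are bi-Lipschitz bijections of $\HH$, and their inverses have Lipschitz constant at most $(1-q)^{-1}$. By approximation, we may therefore replace $\phi$ by an independent random vector with a density $\rho$.

Let $\psi$ be such that no $\psi_v^\rin$ vanishes, which excludes a null set. Put $a_v=\psi_v^\rin/|\psi_v^\rin|$. Then $F$ is smooth near $\psi$, and $DF(\psi)$ is obtained from $U$ by replacing each $O_v$ by $u_va_v^T$. A real matrix $M$ with $\|M\|<1$ satisfies $\det(1-M)>0$. Hence the densities of the two solutions at $\psi$ are the expectations of
\begin{equation}\label{eq:dens}
	\rho(\psi-qU\psi)\det(1-qU)\qquad\text{and}\qquad\rho\bigl(\psi-qF(\psi)\bigr)\det\bigl(1-qDF(\psi)\bigr),
\end{equation}
without absolute values.

For this fixed $\psi$, we couple the two models by setting $u_v=O_va_v$. Then $U\psi=F(\psi)$. Conditionally on all the $u_v$, we have
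\[
	O_v=u_va_v^T+R_vO_v'R_v'^{\,T}.
\]
Here, the columns of $R_v$ and $R_v'$ are orthonormal bases of $u_v^\perp$ and $a_v^\perp$, and the $O'_v\in O(n_v-1)$ are independent and Haar distributed.

Each row of each $O_v'$ enters $U$ through a term of rank one, so $\det(1-qU)$ is an affine function of that row. Multiplying the rows by independent random signs does not change their law, and averaging over the signs replaces every row by zero. Thus,
\[
	\EE\bigl[\det(1-qU)\bigm|(u_v)\bigr]=\det\bigl(1-qDF(\psi)\bigr),
\]
and the two expressions in \eqref{eq:dens} have the same expectation.
\end{proof}

\begin{definition}
Let $\beta\colon E\to(0,\infty)$, and put $\beta_x=\sum_{e^-=x}\beta_e$ for each vertex $x$. Under $\PP_\beta$, we are given the following independent random variables:
\begin{itemize}
\item for each node $v$, a Dirichlet vector $(\omega_e)_{e^-=v}$ with parameters $(\beta_e)_{e^-=v}$;
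\item for each input edge $e$, a variable $\gamma_e$ with density $\gamma^{\beta_e-1}\exp(-\gamma)/\Gamma(\beta_e)$.
\end{itemize}
We call these the \emph{environment}, and denote the expectation by $\EE_\beta$. The \emph{walk} in this environment leaves a node along $e$ with probability $\omega_e$. Throughout, we set
\[
	\alpha_e=n_e/2 .
\]

A \emph{path} is a sequence $\xi=(e_1,\dots,e_k)$ of consecutive edges which starts and ends at terminals and meets only nodes in between. Let $N_e(\xi)$ and $N_v(\xi)$ count its passages through $e$ and through the node $v$, and let $P^\omega(\xi)=\omega_{e_2}\dotsm\omega_{e_k}$.
\end{definition}

The walk reaches a terminal almost surely, so the numbers $P^\omega(\xi)$ with a given first edge add up to $1$.

\begin{theorem}\label{thm:corr}
Let $\psi$ be the scattering state of an input $\phi$. Then the family $(|\psi_e|^2)_{e\in E}$ has the same law as the family
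\[
	z_e=\sum_\xi|\phi_{e_1(\xi)}|^2\,P^\omega(\xi)\,N_e(\xi),\qquad e\in E,
\]
under $\PP_\alpha$.
\end{theorem}

\begin{proof}
For $e^-=v\in V$, let $\omega_e$ be the squared norm of the component of $u_v$ in $\RR^{n_e}$. These variables form independent Dirichlet vectors with parameters $\alpha_e$. If $\psi=qF(\psi)+\phi$, then $z^q_e=|\psi_e|^2$ satisfies
\[
	z^q_e=|\phi_e|^2\quad\text{on input edges},\qquad z^q_e=q^2\omega_e\sum_{f^+=e^-}z^q_f\quad\text{on all others}.
\]
Solving by iteration, we see that $z^q$ increases to $z$ as $q\uparrow1$. On the other hand, $(1-qU)^{-1}\phi\to(1-U)^{-1}\phi$ almost surely, by Lemma~\ref{lem:inv}. Now apply Proposition~\ref{prop:key}.
\end{proof}

\begin{remarks}
The theorem concerns one input at a time. It determines $\EE g$, but not the law of $g$.

The proof does not apply to Haar measure on $SO(n_v)$, because the signs of the rows can no longer be flipped independently. Nor does it apply to $U(n_v)$, where the Jacobian is the squared modulus of a determinant.
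\end{remarks}

We give a first application. On $\ZZ^d$, with $n$ channels on every edge and no terminals, $U$ is an orthogonal operator on $\ell^2$. Fix a channel $c$ on an edge which ends at the origin, and put
\[
	\psi=(1-qU)^{-1}\delta_c,\qquad\varrho_q(x)=|\psi_x^\rin|^2/\|\psi\|^2 .
\]
The probability measure $\varrho_q$ describes the spread of a wave of quasi-energy zero with lifetime of order $(1-q)^{-1}$. Let $(x_k)$ be the walk started at the origin in a Dirichlet environment on $\ZZ^d$ with parameters $n/2$, and let $P_0^\omega$ be its law.

\begin{corollary}\label{cor:diff}
The random measure $\varrho_q$ has the same law as
\[
	(1-q^2)\sum_{k\ge0}q^{2k}P_0^\omega(x_k=\cdot\,).
\]
If $d\ge3$ and $n\ge n_0(d)$, then there is a constant $D>0$ such that for all $\kappa\in\RR^d$,
\[
	\sum_x\exp\bigl(i\sqrt{1-q^2}\,\kappa\cdot x\bigr)\,\varrho_q(x)\longrightarrow\frac1{1+D|\kappa|^2}\quad\text{in probability, as }q\uparrow1 .
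\]
\end{corollary}

\begin{proof}
Proposition~\ref{prop:key} extends to $\ZZ^d$. Indeed, for either equation, the $k$-th iterate starting from $0$ is the same as in a sufficiently large box, and it lies within $q^k/(1-q)$ of the solution.

In the non-linear model, $a(x)=|\psi_x^\rin|^2$ is summable and non-zero, and satisfies $a(y)=q^2\sum_xa(x)\omega_{(x,y)}$ for $y\ne0$. Hence $a$ is a multiple of $\sum_kq^{2k}P_0^\omega(x_k=\cdot\,)$. This proves the first claim.

For the second, we use the main theorem of \cite{BK91}. It concerns nearest-neighbour walks on $\ZZ^d$, $d\ge3$, whose transition vectors are i.i.d., with a law invariant under lattice symmetries, and satisfy
\[
	\EE\exp\bigl(t(\omega_e-\tfrac1{2d})\bigr)\le\exp(t^2\epsilon^2)\quad(t\in\RR),\qquad\PP\bigl(\omega_e\le\tfrac1{2d}\exp(-N)\bigr)\le\exp(-\Gamma N)\quad(N\ge1).
\]
If $\epsilon$ is small and $\Gamma$ is large, then in almost every environment, the diffusively rescaled walk converges to a Brownian motion with deterministic, positive diffusion constant.

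In our case, $\omega_e$ has the Beta law with parameters $\frac n2$ and $(2d-1)\frac n2$. The first condition holds with $\epsilon^2=1/(8dn)$, by \cite{MA17}. The second holds with $\Gamma=n/8$ for large $n$, by Markov's inequality for $\omega_e^{-n/4}$ and Stirling's formula. Averaging the Gaussian characteristic function over the geometric time gives the stated limit.
\end{proof}

\section{Ohm's law as a lower bound}\label{sec:ohm}

The advantage of the classical description is that its parameters can be varied continuously. To exploit this, we feed the input edges with the random intensities $\gamma_e$.

\begin{definition}
The \emph{flux} along a path $\xi$ is $Z(\xi)=\gamma_{e_1}P^\omega(\xi)$. Its mean is
\begin{equation}\label{eq:w}
	w_\beta(\xi)=\EE_\beta Z(\xi)=\frac{\prod_{e\in E}(\beta_e)_{N_e(\xi)}}{\prod_{v\in V}(\beta_v)_{N_v(\xi)}},
\end{equation}
where $(b)_N=b(b+1)\dotsm(b+N-1)$. We say that $\beta$ is \emph{balanced} if $\sum_{e^+=v}\beta_e=\beta_v$ at every node. We write $\check\beta_e=\beta_{\check e}$, and $\check\xi$ for the reversed path.
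\end{definition}

From the form of the densities, we have for non-negative or integrable functions $f$ of the environment
\begin{equation}\label{eq:post}
	\EE_\beta[Z(\xi)f]=w_\beta(\xi)\,\EE_{\beta+N(\xi)}[f].
\end{equation}
If $\beta$ is balanced, then so is $\beta+N(\xi)$. The first part of the following lemma is the time reversal property of \cite{Sa11}.

\begin{lemma}\label{lem:rev}
Let $\beta$ be balanced.
\begin{enumerate}
\item We have $w_\beta(\xi)=w_{\check\beta}(\check\xi)$ for every path $\xi$.
\item Let $T$ be a set of output edges, and let $X$ be the total flux along the paths whose last edge is in $T$. Then the mean and the variance of $X$ both equal $\beta(T)=\sum_{e\in T}\beta_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim is immediate from \eqref{eq:w}. It shows that $\EE_\beta X$ is the sum of $w_{\check\beta}$ over the paths whose first edge is the reverse of an edge in $T$. This sum is $\beta(T)$. Applying this to $\beta+N(\xi)$, we obtain from \eqref{eq:post} that $\EE_\beta X^2=\beta(T)(\beta(T)+1)$.
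\end{proof}

Now let $\partial=A\sqcup B$. Put $j(\xi)=\one(\xi\text{ ends in }B)-\one(\xi\text{ starts in }B)$, and define the \emph{net current} by
\[
	J=\sum_\xi j(\xi)Z(\xi).
\]
It is bounded in modulus by the sum of the $\gamma_e$.

\begin{lemma}\label{lem:J}
For balanced $\beta$, we have
\begin{equation}\label{eq:meanJ}
	\EE_\beta J=\sum_{e^+\in B}\beta_e-\sum_{e^-\in B}\beta_e .
\end{equation}
Moreover,
\begin{equation}\label{eq:nyq}
	\EE g=2\sum_{\xi\colon A\to B}w_\alpha(\xi)=\sum_\xi j(\xi)^2w_\alpha(\xi)=\EE_\alpha J^2 .
\end{equation}
\end{lemma}

\begin{proof}
Equation \eqref{eq:meanJ} follows from Lemma~\ref{lem:rev}. The first equality in \eqref{eq:nyq} is Theorem~\ref{thm:corr}, since $n_e=2\alpha_e$. The second follows by reversal, since $\check\alpha=\alpha$. Finally, \eqref{eq:meanJ} gives $\EE_{\alpha+N(\xi)}J=j(\xi)$, so the third follows from \eqref{eq:post}.
\end{proof}

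Let $\Psi=\Gamma'/\Gamma$. For $\theta\colon E\to\RR$, the density of $\PP_{\beta+s\theta}$ with respect to $\PP_\beta$ is differentiable in $L^2(\PP_\beta)$ at $s=0$. Its derivative is the \emph{score}
\[
	S_\theta=\sum_{e\text{ input}}\theta_e\bigl(\log\gamma_e-\Psi(\beta_e)\bigr)+\sum_{v\in V}S_v,\qquad S_v=\sum_{e^-=v}\theta_e\bigl(\log\omega_e-\EE_\beta\log\omega_e\bigr).
\]
The summands are independent and centred, and
\[
	\EE_\beta S_v^2=\sum_{e^-=v}\theta_e^2\Psi'(\beta_e)-\Bigl(\sum_{e^-=v}\theta_e\Bigr)^2\Psi'(\beta_v).
\]
Hence, for $f\in L^2(\PP_\beta)$,
\begin{equation}\label{eq:score}
	\frac d{ds}\EE_{\beta+s\theta}f\Big|_{s=0}=\EE_\beta[fS_\theta],\qquad\EE_\beta S_\theta^2\le\sum_{e\in E}\theta_e^2\Psi'(\beta_e).
\end{equation}

For positive edge conductances $c_e=c_{\check e}$, let $\mathcal C(c)$ be the effective conductance between $A$ and $B$ of the resistor network. We set $g_{\mathrm{Ohm}}=\mathcal C(n)$.

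\begin{theorem}\label{thm:ohm}
In every network,
\[
	\EE g\ge\mathcal C(c),\qquad\text{where}\quad c_e=\frac2{\Psi'(n_e/2)}.
\]
We have $c_e\ge4n_e/\pi^2$, and $c_e/n_e\to1$ as $n_e\to\infty$. In particular, \eqref{eq:ohm-intro} holds.
\end{theorem}

\begin{proof}
Let $\iota$ be a unit flow from $A$ to $B$, with $\iota_{\check e}=-\iota_e$, and put $\theta=\iota/2$. For small $s$, the weights $\alpha+s\theta$ are positive and balanced, and \eqref{eq:meanJ} gives $\EE_{\alpha+s\theta}J=s$. By \eqref{eq:score},
\begin{equation}\label{eq:ward}
	\EE_\alpha[JS_\theta]=1 .
\end{equation}
The Cauchy--Schwarz inequality and \eqref{eq:nyq} now yield
\[
	1\le\EE g\cdot\sum_{\{e,\check e\}}\iota_e^2/c_e .
\]
By Thomson's principle, the minimum of the sum over $\iota$ is $1/\mathcal C(c)$.

Finally, the formula
\[
	b\,\Psi'(b)=\int_0^\infty\frac{t/b}{1-\exp(-t/b)}\exp(-t)\,dt
\]
shows that $b\,\Psi'(b)$ decreases to $1$ as $b\to\infty$. Its value at $b=\frac12$ is $\pi^2/4$.
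\end{proof}

\begin{example}
Consider a box in $\ZZ^d$ with length $L$ and $M^{d-1}$ sites in each cross-section, with $n$ channels on every edge and terminals on the two end faces. Then
\[
	\EE g\ge\frac{4n}{\pi^2}\,\frac{M^{d-1}}L .
\]
Thus, the conductivity is bounded below in every dimension, even for $n=1$.
\end{example}

\section{The $\sigma$-model}\label{sec:sigma}

We now express the conductance as a Berezin integral. This section is not needed for the next one.

Let $u=(t,s,\zeta,\bar\zeta)$ be the coordinates of $\RR^{2|2}$, with complex-valued superfunctions, and put
\[
	\langle u,u'\rangle=\cosh(t-t')+\exp(t+t')\bigl(i(s-s')+\tfrac12\bar\zeta\zeta+\tfrac12\bar\zeta'\zeta'-\bar\zeta\zeta'\bigr).
\]
This is the Hermitian product of two unit vectors of $\mathbb C^{1,1|1}$, written in horospherical coordinates on the complex hyperbolic superspace of complex dimension $1|1$. That space is one of the two components of the class D target \cite{BSZ00}. The numerical part $\langle u,u'\rangle_0$ has real part at least $1$, so the principal powers of $\langle u,u'\rangle$ are defined.

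We use the density $|Du|=\pi^{-1}|D(t,s,\zeta,\bar\zeta)|$, with signs chosen such that the odd integral of $\exp(-\bar\zeta M\zeta)$ is $\det M$. Integrals are taken in the sense of \cite{AHP12}, with respect to the retraction associated with the coordinates $(t,s)$.

\begin{proposition}\label{prop:sigma}
Assume that $n_e\ge3$ for all $e$. For $\lambda\in\RR$, fix $u_x=(0,0,0,0)$ on $A$ and $u_x=(0,\lambda,0,0)$ on $B$. Then the integral
\[
	\mathcal Z(\lambda)=\int\prod_{v\in V}|Du_v|\prod_{e\in E}\langle u_{e^-},u_{e^+}\rangle^{-n_e/2}
\]
exists and equals $\EE_\alpha\exp(i\lambda J)$. In particular, $\mathcal Z(0)=1$ and $-\mathcal Z''(0)=\EE g$.
\end{proposition}

\begin{proof}
We have $|\langle u,u'\rangle_0|=\cosh(\frac12\mathrm{dist})$, where the distance is that between the points $(2s,\exp(-2t))$ and $(2s',\exp(-2t'))$ of the hyperbolic upper half-plane. Expand the integrand in the odd variables. A bilinear term from the edge $(x,y)$ comes with the factor $\exp(t_x+t_y)/\langle u_x,u_y\rangle_0$. Its modulus is at most $\exp(t_x+t_y)$, and also at most $2\exp(2\min(t_x,t_y))$. So the top coefficient is bounded by a constant times
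\[
	\prod_v\exp(2t_v)\prod_{\{e,\check e\}}\cosh(\tfrac12\mathrm{dist}_e)^{-n_e}.
\]
Up to a constant, $\exp(2t)\,dt\,ds$ is the hyperbolic area. Since $n_e>2$, integration along a spanning forest rooted at $\partial$ shows that the integral exists.

Put $m_x=\exp(2t_x)$. On each edge, we use
\[
	a^{-\alpha_e}=\frac1{\Gamma(\alpha_e)}\int_0^\infty y^{\alpha_e-1}\exp(-ya)\,dy,
\]
and substitute $y=k_e\exp(t_{e^-}-t_{e^+})$. The resulting powers of $m$ cancel, because $\check\alpha=\alpha$. Let $z_e=m_{e^-}k_e$, and let $z_x^\rin$ and $z_x^\rout$ be the sums of $z$ over the edges entering and leaving $x$. The odd integral is $\det M$, where $M_{vv}=\frac12(z_v^\rin+z_v^\rout)$ and $M_{vv'}=-z_{(v,v')}$. The variables $s$ appear only through
\[
	\exp\Bigl(i\sum_{v\in V}s_v(z_v^\rin-z_v^\rout)+i\lambda I\Bigr),\qquad I=\sum_{x\in B}(z_x^\rin-z_x^\rout).
\]
For fixed $t$, the rest of the integrand, extended by zero to all real $k$, is continuous and decays exponentially, because $\alpha_e>1$. By Fourier inversion, the integral over $s$ therefore produces $\prod_v2\pi\,\delta(z_v^\rin-z_v^\rout)$.

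On the support of this measure, the remaining exponent is
\[
	-\frac12\sum_ez_e\bigl(m_{e^-}^{-1}+m_{e^+}^{-1}\bigr)=-\sum_ek_e .
\]
Moreover, $\det M=\det\Delta\cdot\prod_vm_v$ there, where $\Delta_{vv}=\sum_{e^-=v}k_e$ and $\Delta_{vv'}=-k_{(v,v')}$. Since $dt_v=dm_v/2m_v$, we arrive at
\[
	\mathcal Z(\lambda)=\int\prod_e\frac{k_e^{\alpha_e-1}\exp(-k_e)\,dk_e}{\Gamma(\alpha_e)}\int_{m>0}dm\,\det\Delta\prod_v\delta(z_v^\rin-z_v^\rout)\,\exp(i\lambda I).
\]
For fixed $k$, the constraints form a linear system for $m$ with matrix $\Delta^T$, and its unique solution is positive. So the inner integral is the value of $\exp(i\lambda I)$ at this solution.

Put $\gamma_e=k_e$ on input edges and $\omega_e=k_e/\Delta_{e^-e^-}$ on all others. This environment has the law $\PP_\alpha$. At the solution, $z_e=\sum_\xi Z(\xi)N_e(\xi)$, whence $I=J$. The last claim follows from \eqref{eq:nyq}.
\end{proof}

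\section{Conductance in the plane}\label{sec:plane}

In $\ZZ^2$, let $|x|$ be the maximum norm, $\Lambda_r(x)=\{y:|y-x|\le r\}$, and $\Lambda_r=\Lambda_r(0)$. Let every edge carry $n$ channels. We denote by $g_L$ the conductance of the network $\Lambda_{2L}$ with terminals $A=\Lambda_L$ and $B=\{|x|=2L\}$.

\begin{theorem}\label{thm:main}
For every $n\ge1$, we have $\EE g_L\to\infty$ as $L\to\infty$.
\end{theorem}

The idea is that a bounded conductance would force the walks to visit a positive fraction of all sites. In a recurrent environment, too little flux reaches a given site for this to happen. In a transient one, a walk would have to fill area while avoiding its own past, and we shall see that this is impossible.

We prepare the proof by four lemmas, which hold in any network. Let $\QQ$ be the finite measure on pairs consisting of an environment and a path which is given by
\[
	\int f\,d\QQ=\EE_\alpha\sum_\xi Z(\xi)f(\xi).
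\]
Given the first edge, $\omega$ has its original law under $\QQ$, and $\xi$ is the walk in this environment. We write $v\in\xi$ if $\xi$ visits the node $v$.

\begin{lemma}\label{lem:hit}
For a node $v$, let $X_v=\sum_{\xi\ni v}Z(\xi)$, and let $p^\partial(v)$ be the probability that the walk started at $v$ reaches $\partial$ before it returns to $v$. Then
\[
	\QQ(v\in\xi)=\EE_\alpha X_v=\alpha_v\,\EE_\alpha p^\partial(v),\qquad\EE_\alpha X_v^2\le\alpha_v(\alpha_v+1).
\]
\end{lemma}

\begin{proof}
Declare $v$ to be a terminal. Then $X_v$ is the flux from $\partial$ to $v$. By Lemma~\ref{lem:rev}\,(1), its mean equals the mean flux from $v$ to $\partial$, which is $\alpha_v\EE_\alpha p^\partial(v)$. Since $X_v$ is at most the total flux into $v$, the bound follows from Lemma~\ref{lem:rev}\,(2).
\end{proof}

The next lemma is a variant of Theorem~\ref{thm:ohm}. It uses the fact that a path depends only on the environment at the nodes which it visits.

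\begin{lemma}\label{lem:range}
Let $\iota$ be a unit flow from $A$ to $B$, and $\theta=\iota/2$. Then
\[
	1\le\EE g\cdot\Bigl(\sum_{e\text{ input}}\frac{\theta_e^2}{\alpha_e}+\sum_{v\in V}\QQ(v\in\xi)\sum_{e^-=v}\theta_e^2\Psi'(\alpha_e)\Bigr).
\]
\end{lemma}

\begin{proof}
Insert the definition of $J$ into \eqref{eq:ward}. The flux $Z(\xi)$ is independent of $S_v$ for $v\notin\xi$, and of $\gamma_e$ for $e\ne e_1$. Moreover, $\EE_\alpha[\gamma_e(\log\gamma_e-\Psi(\alpha_e))]=1$. Hence
\[
	1=\int j(\xi)\Bigl(\frac{\theta_{e_1}}{\alpha_{e_1}}+\sum_{v\in\xi}S_v\Bigr)\,d\QQ .
\]
When the walk first arrives at a node, the environment there is independent of its history and of the environment at the nodes seen before. So the $S_v$, listed in the order of discovery, are martingale differences. The square of the bracket thus has the integral
\[
	\sum_{e\text{ input}}\theta_e^2/\alpha_e+\sum_v\QQ(v\in\xi)\,\EE_\alpha S_v^2 .
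\]
Since $\int j^2\,d\QQ=\EE g$ by \eqref{eq:nyq}, the Cauchy--Schwarz inequality gives the claim.
\end{proof}

If a flow is not conserved, then reversal fails by an amount which measures how many nodes a path visits. This gives an upper bound for the range of the walk.

\begin{lemma}\label{lem:obst}
Let $\beta$ be balanced, and let $x$ be a terminal. Let $\theta\colon E\to\RR$ vanish on the edges leaving $x$, and assume that
\[
	\mu(v)=\sum_{e^+=v}\theta_e-\sum_{e^-=v}\theta_e\ge0\quad\text{for all }v\in V.
\]
Then
\[
	\sum_{\xi\text{ from }x}w_\beta(\xi)\sum_{v\in\xi}\frac{\mu(v)}{\beta_v}\le\Bigl(\beta_x\sum_{e\in E}\theta_e^2\Psi'(\beta_e)\Bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $s>0$ be small, and put $b=\beta+s\theta$. Then $\check b_v=b_v+s\mu(v)$ at each node. By \eqref{eq:w},
\[
	w_{\check b}(\check\xi)=w_b(\xi)\prod_v\frac{(b_v)_{N_v(\xi)}}{(b_v+s\mu(v))_{N_v(\xi)}}\le w_b(\xi)\prod_{v\in\xi}\frac{b_v}{b_v+s\mu(v)}.
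\]
Let $X$ be the total flux into $x$, and sum over the paths $\xi$ which start at $x$. The left-hand sides add up to $\EE_{\check b}X$. The numbers $w_b(\xi)$ add up to $\beta_x$, which equals $\EE_{\check\beta}X$ by Lemma~\ref{lem:rev}. Therefore,
\[
	\frac{\EE_{\check\beta}X-\EE_{\check b}X}s\ge\sum_{\xi\text{ from }x}w_b(\xi)\,\frac1s\Bigl(1-\prod_{v\in\xi}\frac{b_v}{b_v+s\mu(v)}\Bigr).
\]
Let $s\downarrow0$, using Fatou's lemma on the right and \eqref{eq:score} on the left. The left-hand side tends to $-\EE_{\check\beta}[XS_{\check\theta}]$. As the score is centred and $X$ has variance $\beta_x$, the Cauchy--Schwarz inequality completes the proof.
\end{proof}

The last lemma concerns a fixed environment. Recall that the \emph{loop erasure} $(\eta_0,\eta_1,\dots)$ of a finite walk is defined as follows: $\eta_0$ is its starting point, and $\eta_{i+1}$ is the vertex which follows the last visit to $\eta_i$. For $D\subseteq V$, let $G_D$ be the Green function of the walk killed on leaving $D$.

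\begin{lemma}\label{lem:loop}
Let $x\in D\subseteq V$. Start the walk at a node outside $D$, and stop it at $\partial$. If it visits $x$, let $\tau$ be the time of the first visit, and let $\KK$ be the part of the loop erasure of the walk up to time $\tau$ which precedes the first vertex in $D$. Then the probability that the walk visits $x$, and visits $\KK$ after time $\tau$, is at most
\[
	1-G_D(x,x)/G_V(x,x).
\]
\end{lemma}

\begin{proof}
Let $\eta$ be the loop erasure of the entire walk, and $V_i=V\setminus\{\eta_0,\dots,\eta_{i-1}\}$. The walk is obtained from $\eta$, in a unique way, by inserting at each node $\eta_i$ a possibly trivial loop in $V_i$. Its probability is the product of the weights of $\eta$ and of these loops. Given $\eta$, the loops are therefore independent, and the $i$-th is chosen with probability equal to its weight divided by $G_{V_i}(\eta_i,\eta_i)$; cf.\ \cite[Chapter~9]{LL10}.

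Let $l$ be the first index with $\eta_l\in D\cup\partial$. For $i<l$, the $i$-th loop avoids $x$ with probability
\[
	\frac{G_{V_i\setminus\{x\}}(\eta_i,\eta_i)}{G_{V_i}(\eta_i,\eta_i)}=\frac{G_{V_{i+1}}(x,x)}{G_{V_i}(x,x)}.
\]
Here we used Cramer's rule $G_W(y,y)=\det(1-\omega)|_{W\setminus\{y\}}/\det(1-\omega)|_W$. The product over $i<l$ is $G_{V_l}(x,x)/G_V(x,x)$. Since $D\subseteq V_l$, it is at least $G_D(x,x)/G_V(x,x)$.

Now suppose that the event in the statement occurs. Among the vertices of $\KK$ visited after time $\tau$, let the $i$-th be the earliest in the order of $\KK$. Then $\eta$ agrees with $\KK$ up to the index $i$, so that $i<l$. The $i$-th loop contains the time $\tau$, and hence the vertex $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We regard $\alpha=n/2$ as a number, and denote by $C$ constants which depend only on $n$. All the environments $\omega$ below are restrictions of a single Dirichlet environment on $\ZZ^2$.

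Let $p_r(x)=1/G_{\Lambda_r(x)}(x,x)$ be the probability that the walk started at $x$ leaves $\Lambda_r(x)$ before it returns to $x$. It decreases to a limit $p_\infty(x)$. We omit $x$ when only the law matters. The walk is irreducible, so the event $\{p_\infty(0)>0\}$ is translation invariant, and has probability $0$ or $1$.

\smallskip
\emph{Step 1. The recurrent case.} Suppose that $p_\infty=0$ almost surely. Let $\iota$ send the amount $(2L+1)^{-1}$ along each of the horizontal segments from $(L,y)$ to $(2L,y)$, $|y|\le L$. Fix $r$. Among the nodes on these segments, all but $CrL$ have distance more than $r$ from the terminals. For those nodes, Lemma~\ref{lem:hit} gives $\QQ(v\in\xi)\le4\alpha\,\EE_\alpha p_r$. For the others, we use the bound $4\alpha$. By Lemma~\ref{lem:range},
\[
	1\le C\,\EE g_L\cdot\bigl(\EE_\alpha p_r+r/L\bigr).
\]
Letting first $L$ and then $r$ tend to infinity, we obtain the theorem in this case.

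\smallskip
\emph{Step 2. The transient case: set-up.} From now on, suppose that $p_\infty>0$ almost surely. Assume, for a contradiction, that $\EE g_L\le2K$ for some constant $K$ and infinitely many $L$.

For such an $L$, we consider the network $\Lambda_{2L}$ whose only terminals are the sites with $|x|=2L$. By \eqref{eq:nyq} and reversal,
\begin{equation}\label{eq:K}
	\QQ(\xi\text{ visits }\Lambda_L)=\tfrac12\EE g_L\le K .
\end{equation}
By Lemma~\ref{lem:hit}, every $x\in\Lambda_{L/2}$ satisfies
\begin{equation}\label{eq:lower}
	4\alpha\,\EE_\alpha p_\infty\le\QQ(x\in\xi)\le4\alpha .
\end{equation}
We shall show that the lower bound here is too large.

Fix $\delta>0$ and positive integers $m,r,k$. Put $\rho_i=2^ir$ for $1\le i\le k$, and assume that $\rho_k\le L/2$. Let $\tau_y$ be the time of the first visit of $\xi$ to $y$. For $x\in\Lambda_{L/2}$ with $x\in\xi$, we make two definitions.
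\begin{itemize}
\item Take the loop erasure of the piece of $\xi$ between its first visit to $\Lambda_L$ and the time $\tau_x$. Let $\KK_x$ be the part of it which precedes the first vertex in $\Lambda_r(x)$.
\item Let $f_i(x)=\rho_i^{-2}\,\#\{y\in\Lambda_{\rho_i}(x):\tau_x\le\tau_y<\infty\}$.
\end{itemize}
Consider the following subsets of $\{x\in\xi\}$:
\begin{gather*}
	\mathcal M_x=\{N_x(\xi)>m\},\qquad\mathcal R_x=\{\xi\text{ visits }\KK_x\text{ after }\tau_x\},\\
	\mathcal G_x=\{x\in\xi\}\setminus(\mathcal M_x\cup\mathcal R_x).
\end{gather*}
Since $1\le\one(f_i\le\delta)+f_i/\delta$ for each $i$, we have
\begin{equation}\label{eq:split}
\begin{split}
	\QQ(x\in\xi)\le{}&\QQ(\mathcal M_x)+\QQ(\mathcal R_x)+\frac1k\sum_{i=1}^k\QQ\bigl(x\in\xi,\ f_i(x)\le\delta\bigr)\\
	&+\frac1{\delta k}\int_{\mathcal G_x}\sum_{i=1}^kf_i(x)\,d\QQ .
\end{split}
\end{equation}
We estimate the four terms in turn.

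\smallskip
\emph{Step 3. Many visits and large loops are rare.} By the Markov property in a fixed environment and Lemma~\ref{lem:hit},
\begin{equation}\label{eq:t1}
	\QQ(\mathcal M_x)\le\EE_\alpha\bigl[X_x(1-p_\infty(x))^m\bigr]\le C\bigl(\EE_\alpha(1-p_\infty)^{2m}\bigr)^{1/2}.
\end{equation}

Next, put $\varepsilon_r(x)=1-p_\infty(x)/p_r(x)$, and let $X$ be the flux along the paths which visit $\Lambda_L$. Apply Lemma~\ref{lem:loop}, with $D=\Lambda_r(x)$, to the walk after its first visit to $\Lambda_L$. Since $G_V(x,x)\le1/p_\infty(x)$, the flux along the paths in $\mathcal R_x$ is at most $X\varepsilon_r(x)$. It is also at most $X_x$. We use the first bound when $\varepsilon_r(x)\le\delta$, and the second otherwise. By \eqref{eq:K} and Lemma~\ref{lem:hit},
\begin{equation}\label{eq:t2}
	\QQ(\mathcal R_x)\le\delta K+C\,\PP_\alpha(\varepsilon_r>\delta)^{1/2}.
\end{equation}

\smallskip
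\emph{Step 4. The future is rarely thin.} Fix a path and an index $i$, and tile $\ZZ^2$ by squares of $\rho_i\times\rho_i$ sites. If $x$ is the $l$-th last site of its tile to be discovered, then $f_i(x)\ge l\rho_i^{-2}$. So each tile contains at most $\delta\rho_i^2$ visited sites with $f_i(x)\le\delta$.

At most $9L^2/\rho_i^2$ tiles meet $\Lambda_{L/2}$, and this box has at least $L^2$ sites. Only paths which visit $\Lambda_L$ contribute, so \eqref{eq:K} gives
\begin{equation}\label{eq:t3}
	\frac1{\#\Lambda_{L/2}}\sum_{x\in\Lambda_{L/2}}\QQ\bigl(x\in\xi,\ f_i(x)\le\delta\bigr)\le9\delta K .
\end{equation}

\smallskip
\emph{Step 5. A future which avoids the past is thin.} Put
\[
	Y=\sum_{r<|y-x|\le\rho_k}|y-x|^{-2}\,\one(\tau_x<\tau_y<\infty).
\]
Summing geometric series, we find that $\sum_if_i(x)\le3+\frac43Y$.

Fix $l\le m$, and condition on the piece of $\xi$ up to its $l$-th visit to $x$, assuming that this visit occurs. This piece determines $\KK_x$. As in \eqref{eq:post}, the conditional environment is Dirichlet with parameters $\beta=\alpha+N$, where $N$ counts the edges of the piece. These weights are balanced at every node other than $x$.

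Declare $x$ and the sites of $\KK_x$ to be terminals. Then $\beta$ is balanced. The continuation of $\xi$ until it next meets a terminal is a path from $x$ in the new network, with law $w_\beta/\beta_x$. Let $Y_l$ be the contribution to $Y$ of the sites first visited during this continuation. On $\mathcal G_x$, we have $Y=\sum_{l\le m}Y_l$, where $Y_l=0$ if there is no $l$-th visit.

The set $\KK_x$ is a nearest-neighbour path which begins at distance at least $L/2$ from $x$ and ends at distance $r+1$. Hence it meets each of the circuits $\{y:|y-x|=\rho\}$, $r<\rho\le\rho_k$. Such a circuit has $8\rho$ sites. Go round it once, starting at a site of $\KK_x$, and put $\theta_e=(8\rho-h)/\rho^2$ on the $h$-th edge traversed. On all other directed edges, put $\theta_e=0$.

In the notation of Lemma~\ref{lem:obst}, we then have $\mu(y)=|y-x|^{-2}$ at the nodes of these circuits, and $\mu=0$ at all other nodes. Moreover,
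\[
	\sum_e\theta_e^2\le\sum_{r<\rho\le\rho_k}\frac{512}\rho\le512\,k .
\]
A site $y$ which has not yet been visited has $\beta_y=4\alpha$. Also, $\beta_x\ge4\alpha$ and $\Psi'(\beta_e)\le\Psi'(\alpha)$. By Lemma~\ref{lem:obst}, the conditional expectation of $Y_l$ is at most
\[
	\frac{4\alpha}{\beta_x}\bigl(512\,k\,\beta_x\Psi'(\alpha)\bigr)^{1/2}\le C\sqrt k .
\]
Summing over $l$, and using the upper bound in \eqref{eq:lower}, we obtain
\begin{equation}\label{eq:t4}
	\int_{\mathcal G_x}\sum_{i=1}^kf_i(x)\,d\QQ\le Cm\sqrt k .
\end{equation}

\smallskip
\emph{Step 6. Conclusion.} Average \eqref{eq:split} over $x\in\Lambda_{L/2}$, and insert \eqref{eq:lower} and \eqref{eq:t1}--\eqref{eq:t4}. The result is
\[
	4\alpha\,\EE_\alpha p_\infty\le10\,\delta K+C\bigl(\EE_\alpha(1-p_\infty)^{2m}\bigr)^{1/2}+C\,\PP_\alpha(\varepsilon_r>\delta)^{1/2}+\frac{Cm}{\delta\sqrt k}.
\]
As $L$ may be taken arbitrarily large, this holds for all $\delta,m,r,k$. Since $p_\infty>0$ almost surely, we have $\varepsilon_r\to0$ almost surely. Let $k$, $r$ and $m$ tend to infinity, in this order, and then let $\delta$ tend to zero. We find that $\EE_\alpha p_\infty=0$, which is a contradiction. This proves the theorem.
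\end{proof}

By Proposition~\ref{prop:sigma}, the theorem can be restated in terms of Berezin integrals.

\begin{corollary}
Let $n\ge3$, and let $\mathcal Z_L$ be the partition function of the $\sigma$-model on the annulus $\{L<|x|<2L\}$, with the boundary values of Proposition~\ref{prop:sigma}. Then the stiffness $-\mathcal Z_L''(0)$ tends to infinity with $L$.
\end{corollary}

\begin{thebibliography}{99}

\bibitem{AALR79} E.~Abrahams, P.~W.~Anderson, D.~C.~Licciardello, T.~V.~Ramakrishnan, \emph{Scaling theory of localization: absence of quantum diffusion in two dimensions}, Phys. Rev. Lett. \textbf{42} (1979), 673--676.

\bibitem{AHP12} A.~Alldridge, J.~Hilgert, W.~Palzer, \emph{Berezin integration on non-compact supermanifolds}, J. Geom. Phys. \textbf{62} (2012), 427--448; arXiv:1106.1967.

\bibitem{BCC02} E.~J.~Beamond, J.~Cardy, J.~T.~Chalker, \emph{Quantum and classical localization, the spin quantum Hall effect, and generalizations}, Phys. Rev. B \textbf{65} (2002), 214301.

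\bibitem{BSZ00} M.~Bocquet, D.~Serban, M.~R.~Zirnbauer, \emph{Disordered 2d quasiparticles in class D: Dirac fermions with random mass, and dirty superconductors}, Nucl. Phys. B \textbf{578} (2000), 628--680.

\bibitem{BK91} J.~Bricmont, A.~Kupiainen, \emph{Random walks in asymmetric random environments}, Comm. Math. Phys. \textbf{142} (1991), 345--420.

\bibitem{CRK01} J.~T.~Chalker, N.~Read, V.~Kagalovsky, B.~Horovitz, Y.~Avishai, A.~W.~W.~Ludwig, \emph{Thermal metal in network models of a disordered two-dimensional superconductor}, Phys. Rev. B \textbf{65} (2001), 012506.

\bibitem{DHY26} J.~Ding, F.~Huang, P.~Yang, \emph{Exponential decay for the two-dimensional Heisenberg model}, arXiv:2611.04908.

\bibitem{DSZ10} M.~Disertori, T.~Spencer, M.~R.~Zirnbauer, \emph{Quasi-diffusion in a 3D supersymmetric hyperbolic sigma model}, Comm. Math. Phys. \textbf{300} (2010), 435--486.

\bibitem{Ef83} K.~B.~Efetov, \emph{Supersymmetry and theory of disordered metals}, Adv. Phys. \textbf{32} (1983), 53--127.

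\bibitem{GKS07} F.~Germinet, A.~Klein, J.~H.~Schenker, \emph{Dynamical delocalization in random Landau Hamiltonians}, Ann. of Math. \textbf{166} (2007), 215--244.

\bibitem{GLR99} I.~A.~Gruzberg, A.~W.~W.~Ludwig, N.~Read, \emph{Exact exponents for the spin quantum Hall transition}, Phys. Rev. Lett. \textbf{82} (1999), 4524--4527.

\bibitem{KP21} G.~Kozma, R.~Peled, \emph{Power-law decay of weights and recurrence of the two-dimensional VRJP}, Electron. J. Probab. \textbf{26} (2021); arXiv:1911.08579.

\bibitem{LL10} G.~F.~Lawler, V.~Limic, \emph{Random Walk: A Modern Introduction}, Cambridge University Press, 2010.

\bibitem{MA17} O.~Marchal, J.~Arbel, \emph{On the sub-Gaussianity of the Beta and Dirichlet distributions}, Electron. Commun. Probab. \textbf{22} (2017), no.~54.

\bibitem{OAI26} OpenAI, \emph{Exponential decay in two-dimensional classical $O(n)$ models}, preprint, 2026, github.com/openai/math.

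\bibitem{RL00} N.~Read, A.~W.~W.~Ludwig, \emph{Absence of a metallic phase in random-bond Ising models in two dimensions: applications to disordered superconductors and paired quantum Hall states}, Phys. Rev. B \textbf{63} (2000), 024404.

\bibitem{Sa11} C.~Sabot, \emph{Random walks in random Dirichlet environment are transient in dimension $d\ge3$}, Probab. Theory Related Fields \textbf{151} (2011), 297--317.

\bibitem{ST15} C.~Sabot, P.~Tarr\`es, \emph{Edge-reinforced random walk, vertex-reinforced jump process and the supersymmetric hyperbolic sigma model}, J. Eur. Math. Soc. \textbf{17} (2015), 2353--2378.

\bibitem{SKR92} L.~Saul, M.~Kardar, N.~Read, \emph{Directed waves in random media}, Phys. Rev. A \textbf{45} (1992), 8859--8866.

\bibitem{SF00} T.~Senthil, M.~P.~A.~Fisher, \emph{Quasiparticle localization in superconductors with spin-orbit scattering}, Phys. Rev. B \textbf{61} (2000), 9690--9698.

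\bibitem{Zir92} M.~R.~Zirnbauer, \emph{Super Fourier analysis and localization in disordered wires}, Phys. Rev. Lett. \textbf{69} (1992), 1584--1587.

\end{thebibliography}

\end{document}
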